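# Exponentially many collisions of equal hard disks via bouncy particle dynamics on contact trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** A system of $n$ equal hard balls in empty space undergoes finitely many collisions, but the growth of the maximal number with $n$ is unknown. Exponential growth is known from dimension three onward. For disks in the plane the best lower bound is cubic, and no superexponential example is known in any dimension. We view the gaps between nearly touching balls as a particle bouncing in an orthant, where each boundary event adds one column of a sparse matrix to the velocity. We then construct 1) a periodic motion of three nearly aligned disks that doubles the collision rate along a planar contact tree, and 2) dense contact graphs whose right angles can be adjusted independently. The first construction gives at least $2^{\lceil n/2\rceil}-1$ collisions of $n$ disks, and raises the known rate in three dimensions from $2^{n/2}$ to $2^{2n/3}$. The second gives $n^{(1/4-o(1))n}$ collisions in dimension $O(\log^2 n)$. Hence no exponential upper bound holds uniformly in the dimension.

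## 1. Introduction

Elastically colliding balls are the basic mechanical model of a gas, and counting their collisions is a classical problem in the theory of billiards. Let $K(n,d)$ be the largest number of collisions that $n$ balls of equal mass and radius can undergo in $\mathbb R^d$. On a line, colliding balls exchange velocities and $K(n,1)=n(n-1)/2$. In higher dimensions even finiteness needs an argument. Vaserstein (1979), answering a question of Sinai, showed that every motion has finitely many collisions. Burago, Ferleger and Kononenko (1998) proved the uniform bound $K(n,d)\le(32n^{3/2})^{n^2}$. For fixed $d$, Burdzy (2022) improved this to $\log K(n,d)\le C_d\,n\log n$.

Lower bounds are more recent. Burdzy and Duarte (2019) constructed more than $n^3/27$ collisions for every $d\ge2$. Burago and Ivanov (2021) then obtained $2^{\lfloor n/2\rfloor}$ collisions in $\mathbb R^3$, and $2^{n-1}-1$ in $\mathbb R^{n-1}$. To our knowledge these remain the best lower bounds, and they leave two questions open. Is the number of collisions in the plane bounded by a polynomial? Is there a constant $C$ with $K(n,d)\le C^n$ in all dimensions? We show that both answers are negative.

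Our setting resembles that of Zhang et al. (2021), who run the bouncy particle sampler (Bouchard-Côté, Vollmer and Doucet, 2018) in an orthant for a model defined on a tree. They observe that a bounce against a coordinate wall involves only one column of a fixed matrix, and they obtain the matrix products they need by traversing the tree. The gaps between nearly touching balls obey a column rule of the same form. We use it to design a trajectory, choosing the columns in one pass from the root of a contact tree to its tips.

As in Burago and Ivanov (2021), we pass to the linearized dynamics near a configuration of touching balls, and rescale the gaps so that slow contacts drive fast ones without feedback. This reduction is theirs, as is the idea of doubling the collision rate with nearly perpendicular contacts. Their doubling uses three almost mutually perpendicular contacts at one ball, which the plane does not allow. In the plane, two contacts that are perpendicular to a third must be opposite to each other. They then interact strongly, and no rescaling separates them.

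To get past this obstacle, we keep the two opposite contacts at the same scale and solve their joint motion exactly. Under periodic kicks they collide in turn, and so they pass on twice as many kicks as they receive. This yields
$$K(n,2)\ge 2^{\lceil n/2\rceil}-1,$$
and the rate $2^{(1-1/d)n}$ in dimension $d$. We then replace the tree by a graph with order $n\log n$ contacts and prove
$$\log K(n,d)\ge c\,n\min\{\sqrt d,\log n\}.$$

## 2. Modeling

### 2.1 Hard balls as a bouncing particle in an orthant

Set the mass and the diameter of each ball to 1. Collect the centers in $x=(x_1,\dots,x_n)\in\mathbb R^{dn}$, with velocity $v$. A motion is *regular* if it is defined for all time and its collisions are binary, not grazing, at distinct times, and finite in number on bounded intervals. We define $K(n,d)$ as the supremum over regular motions. We use the standard fact that Lebesgue-almost every initial state generates a regular motion (Alexander, 1975; Gallagher, Saint-Raymond and Texier, 2013, Chapter 4).

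A *configuration* is a point $x$ with $|x_i-x_j|\ge1$ for all $i\ne j$. Its *contacts* are the pairs for which equality holds. A pair $e=\{i,j\}$ has gap $g_e(x)=|x_i-x_j|-1$. Put $G_{ef}(x)=\frac12\langle\nabla g_e(x),\nabla g_f(x)\rangle$, so that
$$
G_{ef}=\begin{cases}1,& e=f,\\ \frac12\cos\angle x_jx_ix_k,& e=\{i,j\},\ f=\{i,k\},\ j\neq k,\\ 0,& e\cap f=\emptyset.\end{cases}\tag{2.1}
$$
A collision of the pair $f$ replaces $v$ by $v-\langle v,\nabla g_f\rangle\nabla g_f$. The vector $g'$ of time derivatives of the gaps therefore changes by a multiple of column $f$:
$$
g'\leftarrow g'-2g'_f\,G_{\cdot f}.\tag{2.2}
$$
An obtuse angle gives a negative entry, so a collision at one contact pushes the other toward closing.

We keep rule (2.2) but allow a constant matrix that need not be symmetric. Let $\mathcal C$ be a finite set and $A$ a $\mathcal C\times\mathcal C$ matrix with unit diagonal. An *$A$-path* is a continuous piecewise linear map $z:[a,b]\to[0,\infty)^{\mathcal C}$ with the following properties.

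1. The set $S_t=\{e:z_e(t)=0\}$ is empty at $t=a$, at $t=b$, and at all but finitely many $t$.
2. If $e\in S_t$, then $z_e'(t-)<0$. If $e,f\in S_t$ are distinct, then $A_{ef}=0$.
3. At every $t\in(a,b)$,
$$
z'(t+)=z'(t-)-2\sum_{f\in S_t}z_f'(t-)\,A_{\cdot f}.\tag{2.3}
$$

An *event* is a pair $(t,e)$ with $e\in S_t$. Simultaneous events are allowed, but by property 2 they do not interact.

Real gaps follow these rules only approximately. Call a continuous, piecewise $C^2$ map $y:[a,b]\to[0,\infty)^{\mathcal C}$ an *$\eta$-perturbation* of $z$ if the following hold, with all bounds taken entrywise.

- The values $y(a)$ and $y'(a)$ are within $\eta$ of $z(a)$ and $z'(a)$.
- There are finitely many times at which a coordinate vanishes, and between them $|y''|\le\eta$.
- At each such time exactly one coordinate $f$ vanishes, $y'_f(t-)<0$, and $y'$ jumps by $-2y_f'(t-)$ times a vector within $\eta$ of $A_{\cdot f}$.

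**Proposition 1.** *For every $A$-path $z$ there is an $\eta>0$ such that every $\eta$-perturbation of $z$ has the same number of events as $z$.*

The proof is a continuity argument, given in Appendix A.

### 2.2 Rescaling of gaps to separate slow and fast contacts

Let $\mathcal C$ now be a set of pairs of balls, and give each $e\in\mathcal C$ an integer *level* $\ell(e)$. We measure the gap $g_e$ in units of $\varepsilon^{\ell(e)}$ for a small $\varepsilon>0$. In these units the matrix in (2.2) becomes
$$B_{ef}=\varepsilon^{\ell(f)-\ell(e)}G_{ef}.$$

Suppose that $A$ is invertible and that $A_{ef}=0$ whenever $\ell(e)<\ell(f)$. We call $A$ *realizable* by $n$ balls in $\mathbb R^d$ if, for all small $\varepsilon$, there is a configuration $x^\varepsilon$ whose set of contacts is exactly $\mathcal C$ and which satisfies
$$
\begin{aligned}
G_{ef}(x^\varepsilon)&=\varepsilon^{\ell(e)-\ell(f)}A_{ef}&&\text{if }\ell(e)>\ell(f),\\
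G_{ef}(x^\varepsilon)&\to A_{ef}\ \text{ as }\varepsilon\to0&&\text{if }\ell(e)=\ell(f).
\end{aligned}\tag{2.4}
$$
In that case $B\to A$. This is immediate when $\ell(e)\ge\ell(f)$. When $\ell(e)<\ell(f)$, the symmetry of $G$ gives $B_{ef}=\varepsilon^{2(\ell(f)-\ell(e))}A_{fe}\to0$.

## 3. Construction

We first give a linear condition under which an $A$-path can be written down explicitly. We then turn such a path into a motion of balls.

### 3.1 Bouncing paths with dyadic event times

For $k\ge1$, let $O_k$ and $E_k$ be the sets of odd and even multiples of $2^{-k}$. We call them the two *clocks of rank $k$*. For a clock $T$, write $T^*$ for the other clock of the same rank. It consists of the midpoints between consecutive points of $T$. We have
$$
O_k\sqcup E_k=E_{k+1},\qquad E_1\cap(0,1)=\emptyset,\qquad |O_k\cap(0,1)|=2^{k-1}.\tag{3.1}
$$

**Proposition 2.** *Let $A$ have unit diagonal and nonpositive off-diagonal entries. Suppose that each $e\in\mathcal C$ has a clock $T_e$ and a speed $\sigma_e>0$ such that*
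$$
\sum_{f\ne e}A_{ef}\,\sigma_f\,\mathbf 1_{T_f}(t)=-\sigma_e\,\mathbf 1_{T_e^*}(t)\qquad\text{for all }t\in(0,1).\tag{3.2}
$$
*Then there is an $A$-path with $\sum_e|T_e\cap(0,1)|$ events.*

*Proof.* Let $r$ be the largest rank in use. On $[a,b]=[2^{-r-1},1-2^{-r-1}]$ define
$$z_e(t)=\sigma_e\operatorname{dist}(t,T_e).$$
This coordinate vanishes exactly on $T_e$, which it approaches with slope $-\sigma_e$. The endpoints $a$ and $b$ belong to no clock in use, and $[a,b]$ contains $T_e\cap(0,1)$.

The slope of $z_e$ jumps by $2\sigma_e$ on $T_e$ and by $-2\sigma_e$ on $T_e^*$. Rule (2.3) prescribes the jump $2\sum_fA_{ef}\sigma_f\mathbf 1_{T_f}(t)$. These agree by (3.2) and $A_{ee}=1$.

Finally, let $t\in T_e\cap T_f$ with $f\ne e$. The right side of (3.2) is then zero, and every term on the left is nonpositive. Hence $A_{ef}=0$. ∎

We will satisfy (3.2) by giving $e$ a set of *drivers*. These are contacts of lower level that share a ball with $e$ and whose clocks partition $T_e^*$ within $(0,1)$.

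### 3.2 Recovering a motion of balls

**Proposition 3.** *If $A$ is realizable by $n$ balls in $\mathbb R^d$ and some $A$-path has $J$ events, then $K(n,d)\ge J$.*

*Proof.* Let $z$ be the path and take $\eta$ from Proposition 1. Fix $\varepsilon$ so small that $B$ is invertible and within $\eta/2$ of $A$. The matrix $G(x^\varepsilon)$ is similar to $B$, so the vectors $\nabla g_e(x^\varepsilon)$, $e\in\mathcal C$, are linearly independent. We can therefore choose $\xi,\zeta\in\mathbb R^{dn}$ with
$$
\langle\nabla g_e(x^\varepsilon),\xi\rangle=\varepsilon^{\ell(e)}z_e(a),\qquad
\langle\nabla g_e(x^\varepsilon),\zeta\rangle=\varepsilon^{\ell(e)}z'_e(a)\qquad(e\in\mathcal C).
$$

Now let $\delta\to0$ with $\varepsilon$ fixed. Since $z(a)>0$, every state within $\delta^2$ of $(x^\varepsilon+\delta\xi,\ \delta\zeta)$ has all gaps positive. Among these states choose one that generates a regular motion $x(t)$, started at time $a$.

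Conservation of energy gives $|v|=O(\delta)$ at all times, so $x(t)=x^\varepsilon+O(\delta)$ on $[a,b]$. Pairs outside $\mathcal C$ have positive gaps at $x^\varepsilon$ and thus do not collide during this interval. Put
$$
y_e(t)=\frac{g_e(x(t))}{\delta\,\varepsilon^{\ell(e)}}\qquad(e\in\mathcal C).
$$
The initial data of $y$ are within $O(\delta)$ of those of $z$. Between collisions, $|g_e''|\le|v_i-v_j|^2/|x_i-x_j|=O(\delta^2)$ for $e=\{i,j\}$, so $y''=O(\delta)$. At a collision of $f$, rule (2.2) changes $y'$ by $-2y_f'(t-)\,(B_{\cdot f}+O(\delta))$.

For small $\delta$, the map $y$ is therefore an $\eta$-perturbation of $z$. It has $J$ events, and each is a collision. ∎

## 4. Application to disks and to balls in low dimension

### 4.1 Background

Consider three aligned balls with two contacts, and write $z_1,z_2$ for their gaps. By (2.1), the entry between the contacts is $-1/2$. Suppose that the gaps have slopes $(-2,1)$. When the first gap closes, the slopes become $(2,-1)$. When the second closes, they become $(1,1)$. If at that moment an outside collision lowers the first slope by 3, the slopes return to $(-2,1)$.

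One kick per period thus sustains two collisions per period. Both involve the middle ball, so both can kick a contact that leaves it at a right angle. Repeating this along a staircase gives our first result.

**Theorem 1.** *For all $n\ge2$ and $d\ge2$,*
$$
K(n,d)\ge2^L-1,\qquad L=n-1-\left\lfloor\frac{n-2}{d}\right\rfloor .
$$
*In particular, $K(n,2)\ge2^{\lceil n/2\rceil}-1$.*

The proof occupies Sections 4.2 and 4.3.

### 4.2 Contact tree and event times

Let $b_1,\dots,b_d$ be the standard basis. We use three kinds of lattice points:

- *hubs* $h_j=\lceil j/2\rceil b_1+\lfloor j/2\rfloor b_2$ for $j\ge0$;
- *side balls* $h_j+b_i$ for $j\ge1$ and $3\le i\le d$, which are absent in the plane;
- *partner balls* $p_j=2h_j-h_{j-1}$ for $j\ge2$.

Start with $h_0$ and $h_1$, joined by a contact. In round $j=1,2,\dots$, attach to $h_j$ its $d-2$ side balls and then $h_{j+1}$. Finish the round by attaching $p_{j+1}$ to $h_{j+1}$. Stop as soon as there are $n$ balls. The contacts form a tree $\mathcal C$ rooted at $h_0$ (Figure 1).

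```
        p2      h4
        |       |
        h2 ---- h3 ---- p3
        |
h0 ---- h1
```
*Figure 1. The contact tree for $n=7$ and $d=2$. The contacts $h_0h_1$, $h_1h_2$, $h_2h_3$, $h_3h_4$ collide 1, 2, 4 and 8 times. The contacts $h_2p_2$ and $h_3p_3$ collide 1 and 3 times.*

Call the contacts $h_jp_j$ *partner contacts* and all others *main contacts*. Each completed round adds $d$ balls and one partner contact, so there are $L$ main contacts. Number them $1,\dots,L$ in order of creation. If main contact $k$ is $h_{j-1}h_j$ and $p_j$ is present, write $k'$ for $h_jp_j$. We assign levels, clocks and speeds as follows.

| Contact | Level | Clock | Speed |
|---|---|---|---|
| main $k$ | $k$ | $O_k$ | 2 |
| partner $k'$ | $k$ | $E_k$ | 1 |

Let main contact $k\ge2$ attach a new ball to the hub $h_j$, and let $k_0$ be the contact $h_{j-1}h_j$. The drivers of $k$ are all contacts of lower level that share a ball with it. These are $k_0,k_0+1,\dots,k-1$, together with $k_0'$ when $j\ge2$. By (3.1), their clocks partition $E_k=O_k^*$ within $(0,1)$. For $j=1$ this uses $k_0=1$ and $E_1\cap(0,1)=\emptyset$. Contact 1 has no drivers and needs none, for the same reason. A partner contact shares no ball with any contact of lower level.

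Define $A$ to have unit diagonal, $A_{kk'}=A_{k'k}=-1/2$, and, for each driver $f$ of $k$,
$$
A_{kf}=\begin{cases}-3/(2\sigma_f),&\text{if }k'\text{ exists},\\ -2/\sigma_f,&\text{otherwise}.\end{cases}\tag{4.1}
$$
All other entries are zero. The matrix is block triangular by level. Its diagonal blocks have determinant $1$ or $3/4$, so it is invertible.

We check (3.2). For a partner contact $k'$, the left side is $-\frac12\cdot2\cdot\mathbf 1_{O_k}=-\mathbf 1_{E_k^*}$. For a main contact with a partner, it is $(-\frac32-\frac12)\mathbf 1_{E_k}=-2\cdot\mathbf 1_{O_k^*}$. For a main contact without a partner, it is again $-2\cdot\mathbf 1_{O_k^*}$. Proposition 2 now gives an $A$-path with at least $\sum_{k=1}^L2^{k-1}=2^L-1$ events.

### 4.3 Placement of the balls

It remains to show that $A$ is realizable. We place the balls from the root to the tips, so that $x^\varepsilon$ converges to the lattice arrangement as $\varepsilon\to0$.

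*Angles at one hub.* Consider a hub $h_j$ with $j\ge1$. It has an incoming contact $k$, possibly a partner contact $k'$, and outgoing main contacts $k+1,\dots,k+r$ with $0\le r\le d-1$. We need unit vectors $u_e$, pointing from the hub along these contacts, such that
$$
\langle u_e,u_f\rangle=2\varepsilon^{\ell(e)-\ell(f)}A_{ef}\quad\text{for }\ell(e)>\ell(f),\qquad \langle u_k,u_{k'}\rangle\to-1 .\tag{4.2}
$$

Let $\nu=h_j-h_{j-1}$. The lattice directions of the outgoing main contacts are orthonormal and lie in $\nu^\perp$. The Gram matrix that (4.2) prescribes for $u_{k+1},\dots,u_{k+r}$ tends to the identity. Applying its square root to those lattice directions gives suitable vectors in $\nu^\perp$.

In the span of these vectors, choose $w$ and $w'$ to have the inner products that (4.2) prescribes for $u_k$ and $u_{k'}$. Both tend to zero. Then
$$
u_k=w-\sqrt{1-|w|^2}\,\nu,\qquad u_{k'}=w'+\sqrt{1-|w'|^2}\,\nu
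$$
complete a solution of (4.2). If $k'$ is absent, we omit $w'$ and $u_{k'}$.

Rotate all these vectors, by a rotation that tends to the identity, so that $u_k$ points to the hub $h_{j-1}$ already placed. Then put the remaining neighbors of $h_j$ at unit distance along their vectors. By (2.1), doing this at every hub establishes (2.4). For small $\varepsilon$, every angle between two contacts at a hub is strictly obtuse.

*No other contacts.* We must check that all pairs outside $\mathcal C$ are more than 1 apart. Use the coordinates (sum, difference) of the first two components of a lattice point. The hub $h_j$ is at $(j,1)$ for odd $j$ and at $(j,0)$ for even $j$. The partner ball $p_j$ is at $(j+1,2)$ for odd $j$ and at $(j+1,-1)$ for even $j$.

Hence the lattice points are distinct. The only pairs outside $\mathcal C$ at lattice distance 1 are
$$\{p_j,h_{j+2}\}\qquad\text{and}\qquad\{h_j+b_i,\ h_{j+1}+b_i\}.$$
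All other pairs outside $\mathcal C$ are at lattice distance at least $\sqrt2$, and they stay more than 1 apart for small $\varepsilon$.

Each exceptional pair is joined by a path of three contacts. Let $P,Q,R,S$ be the successive centers along it in $x^\varepsilon$. The angles at $Q$ and $R$ are strictly obtuse, so
$$
|P-S|\ge\langle P-S,Q-R\rangle=\langle P-Q,Q-R\rangle+1+\langle R-S,Q-R\rangle>1 .
$$
Thus $x^\varepsilon$ is a configuration with contact set exactly $\mathcal C$. Proposition 3 completes the proof of Theorem 1. ∎

## 5. Application to balls in high dimension

In Section 4 each contact at most doubles the collision rate, and a tree has only $n-1$ contacts. To go beyond exponential growth we use a graph with many more edges than vertices. Its cycles tie the angles together, while (2.4) requires us to prescribe every angle exactly. We resolve this by finding an embedding in which all the angles are right and can be varied independently.

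**Theorem 2.** *Let $s\ge2$, $m=2s+1$ and $N=2\binom ms$. If $d\ge9m^2$ and $n\ge N+2$, then*
$$
\log_2K(n,d)\ge\frac{(s-1)N}{2}\left\lfloor\frac n{N+2}\right\rfloor .
$$

The proof occupies Sections 5.1 to 5.3.

### 5.1 Event times along a Hamilton path

Let $\Gamma$ be a graph with edge set $\mathcal C$ and a Hamilton path through its vertices $1,\dots,n_0$, in that order. For each $t<n_0$, list the $r_t\ge1$ edges from $t$ to later vertices, with $\{t,t+1\}$ last. Concatenate these lists, and let the level of an edge be its position. Assign clocks and drivers as follows.

1. The edges of list 1 get the clocks $O_1,\dots,O_{r_1}$. The drivers of each are the edges before it in the list.
2. For $t\ge2$, suppose that the edge $\{t-1,t\}$ has a clock $T$ of rank $k$. The edges of list $t$ get the clocks $T^*,O_{k+1},\dots,O_{k+r_t-1}$. The drivers of each are $\{t-1,t\}$ and the edges before it in the list.

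By (3.1), the clocks of the drivers of any edge $e$ partition $T_e^*$ within $(0,1)$. Set all speeds to 1. Let $A$ have unit diagonal, $A_{ef}=-1$ when $f$ drives $e$, and zeros elsewhere. Then $A$ is triangular and invertible, and (3.2) holds.

The last rank reached is $r_1+\sum_{t\ge2}(r_t-1)=|\mathcal C|-n_0+2$. Every odd clock up to this rank is in use. Proposition 2 therefore gives an $A$-path with at least
$$
2^{|\mathcal C|-n_0+2}-1\tag{5.1}
$$
events.

### 5.2 A dense contact graph

Let $\Lambda$ be the set of $u\in\mathbb Z^m$ whose coordinates sum to $s$ or $s+1$. Join two points of $\Lambda$ when their $\ell_1$ distance is 1. The subgraph $M$ induced on $\Lambda\cap\{0,1\}^m$ is the middle levels graph. It has $N$ vertices, each of degree $s+1$. Mütze (2016) proved that it has a Hamilton cycle for every $s\ge1$.

Write $b_1,\dots,b_m$ for the standard basis of $\mathbb Z^m$. Deleting one edge of the cycle gives a Hamilton path of $M$ from some $o$ to $o+b_\alpha$, where $o$ has coordinate sum $s$ and $o_\alpha=0$. Choose $\beta\ne\alpha$ with $o_\beta=0$, and $\gamma$ with $o_\gamma=1$. Put $w=2b_\alpha-b_\beta-b_\gamma$ and $j=\lfloor n/(N+2)\rfloor$.

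The translates $M+iw$, for $0\le i<j$, are disjoint because their $\alpha$-coordinates lie in $\{2i,2i+1\}$. Link the end of the path in translate $i$ to the start of the path in translate $i+1$ through the two points
$$
o+b_\alpha-b_\beta+iw,\qquad o+2b_\alpha-b_\beta+iw .
$$
Neither lies in a translate. By its $\alpha$-coordinate, the first could only lie in translate $i$, relative to which its $\beta$-coordinate is $-1$. The second could only lie in translate $i+1$, relative to which its $\gamma$-coordinate is 2. The linking points have distinct $\alpha$-coordinates, so they are distinct.

Let $\Gamma$ be the subgraph of $\Lambda$ induced on the translates and the linking points. It has a Hamilton path and $n_0=jN+2(j-1)\le n$ vertices. It has at least $jN(s+1)/2+3(j-1)$ edges. The count (5.1) is therefore at least $2^{jN(s-1)/2}$.

### 5.3 Placement of the balls

By Bertrand's postulate there is a prime $p$ with $m<p<2m$. Following the construction of constant weight codes by Graham and Sloane (1980), give $u\in\Lambda$ the color
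$$
\chi(u)=\Big(\sum_iu_i,\ \ \sum_i i\,u_i\bmod p,\ \ \sum_i i^2u_i\bmod p\Big).
$$
There are at most $2p^2$ colors.

Distinct points at $\ell_1$ distance at most 4 have distinct colors. To see this, suppose that $\chi(u)=\chi(u')$. The coordinate sums agree, so $u-u'=b_{i_1}+b_{i_2}-b_{i_3}-b_{i_4}$, with repeated indices allowed. The multisets $\{i_1,i_2\}$ and $\{i_3,i_4\}$ have the same sum and the same sum of squares modulo $p$. As $p$ is odd, they also have the same product, so they are the roots of the same quadratic over $\mathbb F_p$. Hence they coincide, and $u=u'$.

Let $\Pi$ be the orthogonal projection of $\mathbb R^m$ onto the vectors with coordinate sum zero. Take one unit vector $\phi_c$ for each color $c$, orthogonal to each other and to $\mathbb R^m$. Place a ball at
$$
x_u=\frac{\sqrt m\,\Pi u+\phi_{\chi(u)}}{\sqrt{m+1}}
$$
for each vertex $u$ of $\Gamma$. This uses at most $m+2p^2\le9m^2\le d$ dimensions. We have
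$$
|x_u-x_{u'}|^2=\frac{m|u-u'|^2-\big(\sum_i(u_i-u_i')\big)^2+2\cdot\mathbf 1\{\chi(u)\ne\chi(u')\}}{m+1}.
$$
This equals 1 at $\ell_1$ distance 1, and it equals 2 at $\ell_1$ distance 2. At larger distances it is at least $(3m-1)/(m+1)>1$. So $x$ is a configuration with contact graph $\Gamma$, in which any two contacts at a ball are perpendicular.

*The angles can be varied independently.* Call two distinct vertices *close* if their $\ell_1$ distance is at most 2. Let $F$ map a placement of the balls to the list of squared distances between close pairs. We claim that the derivative of $F$ at $x$ is surjective.

A vertex $u$ and all vertices close to it are pairwise within distance 4. Their colors are distinct, so their centers are affinely independent. The vectors $x_u-x_{u'}$, with $u'$ close to $u$, are therefore linearly independent.

Now choose infinitesimal displacements of the balls one at a time. When we reach $u$, this independence lets us prescribe the first-order change in its squared distance to every close vertex already handled. The claim follows. By the implicit function theorem, every list sufficiently near $F(x)$ is attained by a placement near $x$.

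*Choice of the angles.* A pair at $\ell_1$ distance 2 has exactly one common neighbor in $\Lambda$. It is therefore the pair of outer endpoints of at most one pair $e,f$ of adjacent edges of $\Gamma$. If there is such a pair, with $\ell(e)>\ell(f)$, prescribe the squared distance
$$2-4\varepsilon^{\ell(e)-\ell(f)}A_{ef}.$$
Leave all other entries of $F(x)$ unchanged.

For small $\varepsilon$ we obtain a configuration $x^\varepsilon$ with contact graph $\Gamma$. The law of cosines and (2.1) give (2.4) for adjacent edges. For disjoint edges both sides of (2.4) vanish. Add $n-n_0$ distant balls that touch nothing. Then $A$ is realizable by $n$ balls in $\mathbb R^d$, and Proposition 3 completes the proof of Theorem 2. ∎

## 6. Comparison with earlier bounds

**Corollary 1.**

1. *For each fixed $d\ge2$, $\log K(n,d)=n^{1+o(1)}$.*
2. *There is an absolute constant $c>0$ such that $\log K(n,d)\ge c\,n\min\{\sqrt d,\log n\}$ for all $n\ge3$ and $d\ge2$.*
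3. *If $d\ge9(\log_2n)^2$, then $K(n,d)\ge n^{(1/4-o(1))n}$ as $n\to\infty$.*

*Proof.* Part 1 combines Theorem 1 with the bound $\log K(n,d)\le C_d\,n\log n$ of Burdzy (2022).

For part 2, take the largest $s\ge2$ allowed in Theorem 2. Since $N\le2^{2s+1}$, this $s$ is at least a constant times $\min\{\sqrt d,\log n\}$. Also $N\lfloor n/(N+2)\rfloor\ge n/3$, which gives the bound. If no $s\ge2$ is allowed, then $\min\{\sqrt d,\log n\}$ is bounded by an absolute constant and Theorem 1 suffices.

For part 3, take $s=\lfloor(\log_2n-\log_2\log_2n-1)/2\rfloor$. Then $9m^2\le d$, $N\to\infty$ and $N\le n/\log_2n$. Hence $N\lfloor n/(N+2)\rfloor=(1-o(1))n$, and Theorem 2 gives $\log_2K(n,d)\ge(1/4-o(1))\,n\log_2n$. ∎

*Table 1. Lower bounds on $K(n,d)$. The first earlier bound is from Burdzy and Duarte (2019), and the others are from Burago and Ivanov (2021).*

| Dimension | Earlier | This work |
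|---|---|---|
| $d=2$ | $n^3/27$ | $2^{\lceil n/2\rceil}-1$ |
| $d=3$ | $2^{\lfloor n/2\rfloor}$ | $2^{(2n-1)/3}-1$ |
| unrestricted | $2^{n-1}-1$ | $n^{(1/4-o(1))n}$ |

## 7. Discussion

We have shown that equal hard disks can collide exponentially many times, so the line is the only dimension with polynomial growth. We have also shown that the exponential rate is unbounded as the dimension grows, and that growth of factorial type occurs once the dimension is of order $\log^2n$. Both proofs reduce the dynamics to the linear condition (3.2) on the columns of a sparse matrix. What remains is to find a configuration with the prescribed angles.

We do not determine the exact order of $\log K(n,d)$. For fixed $d\ge2$ it lies between constant multiples of $n$ and $n\log n$. Without a restriction on $d$, it lies between constant multiples of $n\log n$ and $n^2\log n$. In fixed dimension a ball has a bounded number of contacts, so one doubling per contact cannot give more than exponential growth. Closing the first gap will need either a different mechanism or a better upper bound.

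Our examples depend on gaps and relative speeds at many widely separated scales. They describe the worst case for an exact event-driven simulation, and they say nothing about a typical gas.

## Appendix A. Stability of bouncing paths

*Proof of Proposition 1.* It suffices to consider a sequence of $\eta$-perturbations $y$ with $\eta\to0$, and to show that eventually $y$ has as many events as $z$. Terms $o(1)$ refer to this limit. Put
$$
V=1+\big(1+2|\mathcal C|\max_{e,f}|A_{ef}|\big)\sup_{t,e}|z_e'(t)|.
$$
Choose $\rho>0$ so that the windows $[\tau-\rho,\tau+\rho]$ around the event times $\tau$ of $z$ are disjoint and lie in $(a,b)$. Require also that $4V\rho<z_e(\tau)$ for every such $\tau$ and every $e\notin S_\tau$.

We proceed through the windows in order. The inductive claim is that, at each endpoint of a window, $y=z+o(1)$ and $y'=z'+o(1)$, and the two paths have had equally many events.

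On an interval outside the windows, $z$ is linear and bounded away from zero. Until its next event, $y$ stays within $o(1)$ of $z$, because $|y''|\le\eta$. So $y$ has no event there, and both estimates persist.

Now consider the window around $\tau$, and write $S=S_\tau$. Call an event of $y$ in this window *unexpected* if its coordinate is outside $S$ or has already had an event in the window. Before the first unexpected event there are at most $|S|$ events. Take them in order, and use $A_{ee}=1$ and $A_{ef}=0$ for distinct $e,f\in S$. For each $e\in S$ we find
$$
y_e'=\begin{cases}z_e'(\tau-)+o(1)&\text{before the event of }e,\\ -z_e'(\tau-)+o(1)&\text{after it.}\end{cases}\tag{A.1}
$$
It follows that every component of $y'$ is bounded in absolute value by $V$.

A coordinate $e\notin S$ therefore stays above $z_e(\tau)-3V\rho-o(1)>0$. By (A.1), a coordinate in $S$ increases after its event. Hence no unexpected event occurs.

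For $e\in S$, equation (A.1) gives $y_e(t)=z_e'(\tau-)(t-\tau)+o(1)$ until the event of $e$. The linear term is negative for $t>\tau$, while $y_e\ge0$. So this event does occur, at time $\tau+o(1)$, and $y$ has exactly $|S|$ events in the window.

Adding their jumps and comparing with (2.3), we get $y'=z'+o(1)$ throughout the window, except on an interval of length $o(1)$ around $\tau$. Since $y'$ is bounded, integration gives $y=z+o(1)$. This completes the induction. ∎
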